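\documentclass[conference,a4paper]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{cite}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\usepackage{graphicx}
\allowdisplaybreaks

\newcommand{\join}{\mathbin{\nabla}}
\newcommand{\bigjoin}{\mathop{\scalebox{1.3}{$\nabla$}}\nolimits}
\newcommand{\Sb}{\overline{S}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Shannon Capacity of Graphs, Optimal Block Lengths, and Algebraic Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the zero-error channel coding problem, the optimal rate is the logarithm of the Shannon capacity $\Theta$ of the characteristic graph. Two questions on $\Theta$ have remained open: whether it can be attained at a finite block length without being attained at length one or two, and whether it can be a rational number that is not an integer. We answer both positively. We derive an exact formula for the capacity of every graph built from one 63-vertex graph and its complement by disjoint unions, AND products and joins. This formula has two consequences. First, the block lengths at which $\Theta$ is attained can form any set of positive integers that is closed under addition. The least such length is arbitrary even for vertex-transitive graphs. Second, every real algebraic number is a Shannon capacity, up to the addition of an integer. For instance, a graph with 134 vertices has capacity $127/8$.
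\end{abstract}

\section{Introduction}

We consider the transmission of a message over $n$ uses of a discrete memoryless channel, when the decoder is never allowed to make an error. This problem goes back to Shannon \cite{shannon}.

\subsection{Characteristic graphs and optimal block lengths}

The channel matters only through its characteristic graph $G$, in which two input symbols are adjacent when they can produce a common output. The zero-error codes of length $n$ are the independent sets of the AND power $G^{\wedge n}$. With $\alpha$ denoting the independence number, the \emph{Shannon capacity} is
\begin{align}
\Theta(G) \doteq \sup_{n \geq 1} \alpha(G^{\wedge n})^{1/n}.
\end{align}
We denote the set of \emph{optimal block lengths} by
\begin{align}
\mathcal{N}(G) \doteq \lbrace n \geq 1 \:|\: \alpha(G^{\wedge n}) = \Theta(G)^n \rbrace.
\end{align}
This set is closed under addition, since codes can be concatenated.

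Alon and Lubetzky \cite{alonlubetzky} pointed out in 2006 that the graphs of known capacity show only three behaviors. The least optimal length is one (e.g.\ perfect graphs), or it is two (e.g.\ the pentagon \cite{lovasz}), or no length is optimal (e.g.\ the pentagon with an isolated vertex). Lavi and Sason \cite[Section 8]{lavisason} list the following two questions as open.
\begin{itemize}
\item[Q1.] Is there a graph whose capacity is attained at a finite length, but neither at length one nor at length two?
\item[Q2.] Is there a graph whose capacity is rational but not an integer?
\end{itemize}

\subsection{Characteristic graph structure in combined channels}

We look for such graphs among combinations of channels. Using two channels in parallel gives the \emph{AND product} ($\wedge$) of their graphs. Choosing one of the two at each step gives the \emph{disjoint union} ($\sqcup$) if their output alphabets are disjoint. It gives the \emph{join} ($\join$) if every input of one can be confused with every input of the other.

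Our starting point is the idea used by Charpenay, Le Treust and Roumy \cite{charpenay} in zero-error source coding. They expand the powers of a disjoint union by distributivity and group the terms by type. A union used with type $P_A$ then behaves like a product whose exponents are proportional to $P_A$. They deduce a criterion for the complementary graph entropy to be linear in $P_A$.

We apply this expansion to channel coding, for a pair of graphs whose rate is not linear in the type but can still be computed. It consists of two linear pieces, which meet at the type that uses both graphs equally often. An optimal code must balance the two graphs, and this constraint determines both its length and its rate.

\subsection{Related work}

Alon and Lubetzky \cite{alonlubetzky} build graphs for which $\alpha(G^{\wedge n})^{1/n}$ jumps at prescribed lengths, but the capacities of these graphs are not determined. Graphs with $\mathcal{N}(G) = \emptyset$ are given by Guo and Watanabe \cite{guo} and by Lavi and Sason \cite{lavisason}. Polynomial expressions in graphs are studied by Schrijver \cite{schrijver} and in \cite{lavisason}. Sason \cite{sason} shows that a lexicographic product has at most the capacity of the AND product, and raises the relation between the two as an open problem.

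The diagonal code in $G \wedge \overline{G}$ is used by Lov\'asz \cite{lovasz} and Haemers \cite{haemers}, and by Alon \cite{alon} to show that $\Theta$ is not additive. Our converse uses a weighted form of the fractional Haemers bound \cite{blasiak,bukhcox}. Taking a geometric mean of two upper bounds is an idea of Hu, Tamo and Shayevitz \cite{hu}. Vrana \cite{vrana} develops such interpolations for the whole asymptotic spectrum of graphs \cite{zuiddam}, and shows that they can improve on both original bounds. The upper bound in Theorem \ref{th:main} is an instance of his interpolation; we prove it directly because we need its equality case.

Our building block is the symplectic graph on $\mathbb{F}_2^6$, studied by Peeters \cite{peeters}. Leung et al.\ \cite{leung} use its representation over $\mathbb{F}_2$, together with the root system $E_7$, to show that entanglement can increase the zero-error capacity.

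\subsection{Contributions}

We show that, for this graph and its complement, the best interpolated bound is tight for \emph{every} expression in $\sqcup$, $\wedge$ and $\join$. The capacity is thus the minimum of an explicit function of one variable.

This settles Q1 and Q2 in a strong form. We characterize the sets $\mathcal{N}(G)$ completely, and we realize every real algebraic number as a capacity up to an integer. We also obtain vertex-transitive graphs with any prescribed least optimal length, or with none. On the way we prove that lexicographic and AND products always have the same capacity.

Section \ref{sec:defs} contains the definitions, Section \ref{sec:main} the main result and Section \ref{sec:cons} its consequences. Two explicit graphs answering Q1 and Q2 are given in Section \ref{sec:ex}. The remaining proofs are in Sections \ref{sec:types}--\ref{sec:alg} and in the appendices.

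\section{Notations and definitions}\label{sec:defs}

Graphs are finite, simple and nonempty. We write $v^n = (v_1, ..., v_n)$, and $\Delta(\mathcal{A})$ for the set of distributions on $\mathcal{A}$. The entropy is denoted by $H$, and the edgeless graph with $n$ vertices by $N_n$. For a weight function $w$ on vertices we put $w(v^n) \doteq \prod_{t \leq n} w(v_t)$.

Two vertices are \emph{confusable} if they are equal or adjacent, and \emph{distinguishable} otherwise. We describe graphs by their distinguishable pairs.

\begin{definition}[Products $\wedge$ and $\circ$]
The AND product $G_1 \wedge G_2$ and the lexicographic product $G_1 \circ G_2$ have vertex set $\mathcal{V}_1 \times \mathcal{V}_2$. The vertices $(a,b)$ and $(a',b')$ are distinguishable:
\begin{itemize}
\item in $G_1 \wedge G_2$, if $a,a'$ or $b,b'$ are distinguishable;
\item in $G_1 \circ G_2$, if $a,a'$ are distinguishable, or if $a = a'$ and $b,b'$ are distinguishable.
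\end{itemize}
By convention $G^{\wedge 0} = N_1$.
\end{definition}

\begin{definition}[Disjoint union $\sqcup$ and join $\join$]
Both $G_1 \sqcup G_2$ and $G_1 \join G_2$ consist of disjoint copies of $G_1$ and $G_2$. Two vertices from different copies are distinguishable in $G_1 \sqcup G_2$, and adjacent in $G_1 \join G_2$.
\end{definition}

\begin{definition}[The graph $S$]
Let $\mathcal{U}$ be the set of the $63$ subsets of $\lbrace 1, ..., 7\rbrace$ of size $1$, $3$ or $5$. Distinct $u,v \in \mathcal{U}$ are distinguishable in $S$ if $|u \cap v|$ is even. They are therefore distinguishable in the complement $\Sb$ if $|u \cap v|$ is odd.
\end{definition}

The set $\mathcal{J}$ of the seven singletons is independent in $S$. The seven lines of a Fano plane are independent in $\Sb$.

\begin{definition}[Composite graph, profile]
The \emph{composite graphs} and their \emph{profiles} $f : [7,9] \rightarrow \mathbb{R}$ are defined recursively.
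\begin{itemize}
\item The graphs $N_1$, $S$, $\Sb$ are composite, with respective profiles $1$, $x$, $63/x$.
\item If $G_1, G_2$ are composite with profiles $f_1, f_2$, then $G_1 \sqcup G_2$, $G_1 \wedge G_2$, $G_1 \join G_2$ are composite, with respective profiles $f_1 + f_2$, $f_1f_2$, $\max(f_1,f_2)$.
\end{itemize}
\end{definition}

\begin{definition}[Graph of a polynomial]
For a monomial $m = X^iY^j$, let $G_m \doteq S^{\wedge i} \wedge \Sb^{\wedge j}$, and call $d(m) \doteq i-j$ its \emph{imbalance}. A nonzero $p \in \mathbb{N}[X,Y]$ is a sum $\sum_{a \in \mathcal{A}} m_a$ of monomials, with repetitions. We let $G_p \doteq \bigsqcup_{a \in \mathcal{A}} G_{m_a}$. Its profile is $\widehat{p}(x) \doteq p(x, 63/x)$.
\end{definition}

For every monomial $m$ and all $x,y \in [7,9]$ we have
\begin{align}
\widehat{m}(y) = \widehat{m}(x) \, (y/x)^{d(m)}. \label{eq:scaling}
\end{align}

\section{Main result}\label{sec:main}

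Theorem \ref{th:main} gives the capacity of all composite graphs. Theorem \ref{th:balance} also gives the optimal block lengths, for joins whose parts have profiles passing through a common point.

\begin{theorem}\label{th:main}
If $G$ is composite with profile $f$, then
\begin{align}
\Theta(G) = \min_{x \in [7,9]} f(x).
\end{align}
\end{theorem}

\begin{theorem}\label{th:balance}
Let $G = \bigjoin_{b \in \mathcal{B}} G_{p_b}$, where $\mathcal{B}$ is finite and $p_b$ is a positive integer multiple of a monomial with imbalance $d_b$. Assume that $\min_b d_b \leq 0 \leq \max_b d_b$, and that for some $x \in (7,9)$ all the $\widehat{p}_b(x)$ have the same value $\theta$. Then $\Theta(G) = \theta$ and
\begin{align}
\mathcal{N}(G) = \Big\lbrace n \geq 1 \:\Big|\: \exists\, b^n \in \mathcal{B}^n, \ \textstyle\sum_{t \leq n} d_{b_t} = 0 \Big\rbrace.
\end{align}
\end{theorem}

\subsection{Proof of Theorem \ref{th:main}}

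We need two lemmas. Lemma \ref{lemma:types} provides the codes, and is where unions are turned into products; it is proved in Section \ref{sec:types}. Lemma \ref{lemma:weights} provides two Kraft-type inequalities, one coming from $\mathbb{F}_2$ and one from $\mathbb{Q}$; it is proved in Section \ref{sec:weights}.

\begin{lemma}\label{lemma:types}
If $G$ is composite with profile $f$, then $\Theta(G) \geq \min_{x \in [7,9]} f(x)$.
\end{lemma}

\begin{lemma}\label{lemma:weights}
Let $G$ be composite with profile $f$, let $\lambda \in [0,1]$ and $x = 7^{1-\lambda}9^{\lambda}$. There are positive weights $w,w'$ on the vertices of $G$ such that $w^{1-\lambda}(w')^{\lambda} \geq 1/f(x)$, and such that for all $n$, every independent set $\mathcal{C}$ of $G^{\wedge n}$ satisfies
\begin{align}
\sum_{v^n \in \mathcal{C}} w(v^n) \leq 1, \qquad \sum_{v^n \in \mathcal{C}} w'(v^n) \leq 1. \label{eq:kraft}
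\end{align}
If $G = \bigjoin_{b} G_{p_b}$ and each $p_b$ is a multiple of a monomial, one can take $w = 1/\widehat{p}_b(7)$ and $w' = 1/\widehat{p}_b(9)$ on $G_{p_b}$.
\end{lemma}

Let $x = 7^{1-\lambda}9^\lambda \in [7,9]$ and let $\mathcal{C}$ be independent in $G^{\wedge n}$. We have
\begin{align}
\frac{|\mathcal{C}|}{f(x)^n} & \leq \sum_{v^n \in \mathcal{C}} w(v^n)^{1-\lambda} w'(v^n)^{\lambda} \label{eq:c1}\\
& \leq \sum_{v^n \in \mathcal{C}} \big( (1-\lambda) w(v^n) + \lambda w'(v^n) \big) \label{eq:c2}\\
& \leq 1; \label{eq:c3}
\end{align}
where \eqref{eq:c1} and \eqref{eq:c3} use Lemma \ref{lemma:weights}, and \eqref{eq:c2} is the weighted AM--GM inequality. Hence $\Theta(G) \leq f(x)$ for all $x \in [7,9]$, and Lemma \ref{lemma:types} concludes. \hfill$\square$

\subsection{Proof of Theorem \ref{th:balance}}

By \eqref{eq:scaling}, the profile is $f(y) = \theta \max_b (y/x)^{d_b}$. The assumption on the signs of the $d_b$ gives $f \geq \theta = f(x)$, so $\Theta(G) = \theta$ by Theorem \ref{th:main}.

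Assume that $\sum_t d_{b_t} = 0$. Then $\prod_t p_{b_t} = c\,(XY)^j$ for some integers $c,j$, and evaluating at $x$ gives $\theta^n = c \cdot 63^j$. The induced subgraph $\bigwedge_t G_{p_{b_t}}$ of $G^{\wedge n}$ is a disjoint union of $c$ copies of $(S \wedge \Sb)^{\wedge j}$. The diagonal $\lbrace (u,u) \:|\: u \in \mathcal{U} \rbrace$ is independent in $S \wedge \Sb$. Thus $\alpha(G^{\wedge n}) \geq c \cdot 63^j$, and $n \in \mathcal{N}(G)$.

Conversely, let $\mathcal{C}$ be independent in $G^{\wedge n}$ with $|\mathcal{C}| = \theta^n$. Use the explicit weights of Lemma \ref{lemma:weights}. Equality holds in \eqref{eq:c2} and $0 < \lambda < 1$, so $w(v^n) = w'(v^n)$ for all $v^n \in \mathcal{C}$. Take any codeword, and let $G_{p_{b_t}}$ be the part containing $v_t$. By \eqref{eq:scaling},
\begin{align}
1 = w(v^n)/w'(v^n) = (9/7)^{\sum_t d_{b_t}},
\end{align}
hence $\sum_t d_{b_t} = 0$. \hfill$\square$

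\section{Consequences}\label{sec:cons}

\subsection{Characterization of the optimal block lengths}

Concatenation of codes turns out to be the only constraint on $\mathcal{N}(G)$. The proof is in Section \ref{sec:semigroup}.

\begin{theorem}\label{th:semigroup}
A set $\mathcal{T}$ of positive integers equals $\mathcal{N}(G)$ for some graph $G$ if and only if it is closed under addition. If $\mathcal{T}$ is nonempty, $G$ can be chosen connected, with an integer capacity.
\end{theorem}

The graphs in Theorem \ref{th:semigroup} are joins of unlike parts. The next theorem, proved in Section \ref{sec:transitive}, shows that the answer to Q1 stays positive when all input symbols play the same role.

\begin{theorem}\label{th:transitive}
For integers $s \geq 0$ and $k \geq 1$, the graph
\begin{align}
T_{s,k} \doteq S^{\wedge s} \wedge \big( \Sb^{\wedge k} \circ S^{\wedge k} \big)
\end{align}
is vertex-transitive, $\Theta(T_{s,k}) = 7^s 63^k$, and
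\begin{align}
\mathcal{N}(T_{s,k}) = \lbrace n \geq 1 \:|\: ns \geq k \rbrace.
\end{align}
\end{theorem}

Thus $T_{1,k}$ first attains its capacity at length $k$. The graph $T_{0,1} = \Sb \circ S$ has capacity $63$ and never attains it. The codes behind this theorem use a chaining argument that works for all graphs. It gives the following result, proved in Appendix \ref{app:lex}.

\begin{proposition}\label{prop:lex}
For all graphs $G_1, G_2$, we have $\Theta(G_1 \circ G_2) = \Theta(G_1 \wedge G_2)$.
\end{proposition}

\subsection{Algebraic values of the capacity}

The proof of the following theorem is in Section \ref{sec:alg}.

\begin{theorem}\label{th:alg}
Let $\xi$ be a real algebraic number. For every large enough integer $N$, there is a graph $G$ with $\Theta(G) = \xi + N$.
\end{theorem}

In particular, every positive integer is the denominator of a rational capacity. A capacity need not be an algebraic integer, and it need not be expressible by radicals.

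\section{Examples}\label{sec:ex}

For Q1, let $G$ be the join of $S \wedge S$ with the disjoint union of six copies of $\Sb$. It has $4347$ vertices and its profile is $\max(x^2, 378/x)$. The two terms are equal at $x = 378^{1/3} \in (7,9)$, and the imbalances are $2$ and $-1$. By Theorem \ref{th:balance},
\begin{align}
\Theta(G) = 378^{2/3} \approx 52.28, \qquad \mathcal{N}(G) = \lbrace 3,6,9, ... \rbrace.
\end{align}
An optimal code of length three is as follows. Send any $(u,v)$ in $S \wedge S$, then $u$ in any of the six copies of $\Sb$, then $v$ in any of the six copies. This gives $63^2 \cdot 6^2 = 378^2$ codewords.

For Q2, let $G' = \Sb \sqcup (S \join N_8)$, which has $134$ vertices. Its profile $63/x + \max(x,8)$ decreases on $[7,8]$. It increases on $[8,9]$, because $8^2 > 63$. By Theorem \ref{th:main},
\begin{align}
\Theta(G') = \frac{63}{8} + 8 = \frac{127}{8}.
\end{align}
No positive power of $127/8$ is an integer, so $\mathcal{N}(G') = \emptyset$.

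\section{Proof of Lemma \ref{lemma:types}}\label{sec:types}

\subsection{Preliminary results}

Lemma \ref{lemma:normal} reduces composite graphs to disjoint unions of products, and Lemma \ref{lemma:monomial} gives codes for these products. Both are proved in Appendix \ref{app:normal}.

\begin{lemma}\label{lemma:normal}
Let $G$ be composite with profile $f$. There is a finite family $(p_b)_{b \in \mathcal{B}}$ of nonzero polynomials in $\mathbb{N}[X,Y]$ such that $f = \max_b \widehat{p}_b$, and each $G_{p_b}$ is isomorphic to an induced subgraph of $G$.
\end{lemma}

\begin{lemma}\label{lemma:monomial}
Every monomial $m$ satisfies $\alpha(G_m) \geq \min(\widehat{m}(7), \widehat{m}(9))$.
\end{lemma}

\subsection{Main proof of Lemma \ref{lemma:types}}

Take $(p_b)_{b \in \mathcal{B}}$ as in Lemma \ref{lemma:normal}, and write $p_b = \sum_{a \in \mathcal{A}_b} m_a$ with disjoint index sets $\mathcal{A}_b$. Let $x$ minimize $f$ on $[7,9]$, let $\theta \doteq f(x)$, and let $\mathcal{B}^* \doteq \lbrace b \:|\: \widehat{p}_b(x) = \theta \rbrace$.

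\textbf{(Choice of the types)} For $b \in \mathcal{B}^*$, define $Q_b \in \Delta(\mathcal{A}_b)$ and its mean imbalance $\delta_b$ by
\begin{align}
Q_b(a) \doteq \frac{\widehat{m}_a(x)}{\theta}, \qquad \delta_b \doteq \sum_{a \in \mathcal{A}_b} Q_b(a)\, d(m_a). \label{eq:Q}
\end{align}
By \eqref{eq:scaling}, the derivative of $\widehat{p}_b$ at $x$ is $\theta\delta_b/x$. If $x < 9$, some $b \in \mathcal{B}^*$ has $\delta_b \geq 0$; otherwise $f$ would decrease to the right of $x$. Likewise, if $x > 7$, some $b \in \mathcal{B}^*$ has $\delta_b \leq 0$.

We can therefore choose $\mu \in \Delta(\mathcal{B}^*)$ so that $\delta \doteq \sum_b \mu(b)\delta_b$ is zero if $7 < x < 9$, nonnegative if $x = 7$, and nonpositive if $x = 9$. In all three cases,
\begin{align}
(y/x)^{\delta} \geq 1 \quad \text{for } y \in \lbrace 7,9 \rbrace. \label{eq:corner}
\end{align}

\textbf{(From unions to products)} Let $n$ be large. For $b \in \mathcal{B}^*$ and $a \in \mathcal{A}_b$, let $n_a \doteq \lfloor n\mu(b)Q_b(a) \rfloor$ and $\ell_b \doteq \sum_{a \in \mathcal{A}_b} n_a$. Let $\ell \doteq \sum_b \ell_b \leq n$. Then $G^{\wedge \ell}$ has an induced subgraph isomorphic to $\bigwedge_{b \in \mathcal{B}^*} G_{p_b}^{\wedge \ell_b}$.

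By distributivity, this subgraph is a disjoint union of products of the graphs $G_{m_a}$, indexed by $\prod_b \mathcal{A}_b^{\ell_b}$. Keep the terms in which each index $a$ appears exactly $n_a$ times. They are all isomorphic to $G_m$, where $m \doteq \prod_a m_a^{n_a}$. Their number $M$ is a product of multinomial coefficients, so by Stirling's formula
\begin{align}
\log M = n \sum_{b \in \mathcal{B}^*} \mu(b) H(Q_b) + o(n). \label{eq:M}
\end{align}
We obtain
\begin{align}
& n \log \Theta(G) \nonumber\\
& \geq \log M + \log \min(\widehat{m}(7), \widehat{m}(9)) \label{eq:a1}\\
& \geq \log M + \log \widehat{m}(x) - O(1) \label{eq:a2}\\
& = n \sum_{b \in \mathcal{B}^*} \mu(b) \sum_{a \in \mathcal{A}_b} Q_b(a) \log \frac{\widehat{m}_a(x)}{Q_b(a)} + o(n) \label{eq:a3}\\
& = n \log \theta + o(n); \label{eq:a4}
\end{align}
where \eqref{eq:a1} uses $\Theta(G)^n \geq \alpha(G^{\wedge \ell}) \geq M\alpha(G_m)$ and Lemma \ref{lemma:monomial}; \eqref{eq:a2} uses \eqref{eq:scaling}, \eqref{eq:corner} and $d(m) = n\delta + O(1)$; \eqref{eq:a3} uses \eqref{eq:M} and the definition of $m$; and \eqref{eq:a4} uses \eqref{eq:Q}. Letting $n \rightarrow \infty$ gives $\Theta(G) \geq \theta$. \hfill$\square$

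\section{Proof of Lemma \ref{lemma:weights}}\label{sec:weights}

\subsection{Preliminary results}

\begin{definition}[Admissible weight]
A \emph{representation} of $G$ over a field $\mathbb{F}$ is a family $(E_v)$ of idempotent $D \times D$ matrices over $\mathbb{F}$, indexed by the vertices, with $E_uE_v = E_vE_u = 0$ whenever $u,v$ are distinguishable. Its weight is $v \mapsto \rank(E_v)/D$. A weight is \emph{$\mathbb{F}$-admissible} for $G$ if it is a pointwise limit of weights of such representations.
\end{definition}

Lemma \ref{lemma:rules} collects the general properties of admissible weights, and is proved in Appendix \ref{app:rules}. Lemmas \ref{lemma:sym} and \ref{lemma:base} concern the graph $S$, and are proved in Appendices \ref{app:sym} and \ref{app:base}.

\begin{lemma}\label{lemma:rules}
Let $w_1,w_2$ be $\mathbb{F}$-admissible for $G_1,G_2$.
\begin{enumerate}
\item Every independent set $\mathcal{C}$ of $G_1$ has $\sum_{v \in \mathcal{C}} w_1(v) \leq 1$.
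\item The weight $(a,b) \mapsto w_1(a)w_2(b)$ is $\mathbb{F}$-admissible for $G_1 \wedge G_2$ and for $G_1 \circ G_2$.
\item For $Q \in \Delta(\lbrace 1,2 \rbrace)$, the weight equal to $Q(i)w_i$ on $G_i$ is $\mathbb{F}$-admissible for $G_1 \sqcup G_2$.
\item The weight equal to $w_i$ on $G_i$ is $\mathbb{F}$-admissible for $G_1 \join G_2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemma:sym}
The automorphism group $\Gamma$ of $S$ is transitive on $\mathcal{U}$. The indicator functions of the sets $\gamma\mathcal{J}$, $\gamma \in \Gamma$, span $\mathbb{R}^{\mathcal{U}}$.
\end{lemma}

\begin{lemma}\label{lemma:base}
Over $\mathbb{F}_2$, the constant weights $1/7$ for $S$ and $1/9$ for $\Sb$ are admissible. Over $\mathbb{Q}$, the constant weights $1/9$ for $S$ and $1/7$ for $\Sb$ are admissible.
\end{lemma}

\subsection{Main proof of Lemma \ref{lemma:weights}}

By items 1 and 2 of Lemma \ref{lemma:rules}, admissible weights satisfy \eqref{eq:kraft}. It is thus enough to find a positive $\mathbb{F}_2$-admissible $w$ and a positive $\mathbb{Q}$-admissible $w'$ with $w^{1-\lambda}(w')^\lambda \geq 1/f(x)$. We proceed by induction on the expression of $G$.

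For $N_1$ take $w = w' = 1$. For $S$ and $\Sb$ use Lemma \ref{lemma:base}, noting that $7^{1-\lambda}9^\lambda = x$ and $9^{1-\lambda}7^\lambda = 63/x$. For a product use item 2 of Lemma \ref{lemma:rules}, and for a join use item 4. For $G_1 \sqcup G_2$, use item 3 over both fields with $Q(i) = f_i(x)/f(x)$. On $G_i$, the geometric mean of the two new weights is then at least $Q(i)/f_i(x) = 1/f(x)$.

For $p = cm$ with $m$ a monomial, this construction gives the constant weights $1/\widehat{p}(7)$ and $1/\widehat{p}(9)$ on $G_p$. Joins leave the weights unchanged, which proves the last claim. \hfill$\square$

\section{Proof of Theorem \ref{th:semigroup}}\label{sec:semigroup}

We already noted that $\mathcal{N}(G)$ is closed under addition, and $\mathcal{T} = \emptyset$ is realized in Section \ref{sec:ex}. Let $\mathcal{T}$ be nonempty and closed under addition, with greatest common divisor $g$. It is a standard fact that $\mathcal{T}$ contains all multiples of $g$ larger than some $L \geq 1$, and that $\mathcal{T}$ is generated by finitely many elements $k_1, ..., k_r$.

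Choose an integer $M > L \max_i k_i$ with $M \equiv 1 \pmod g$. Consider the $2r$ imbalances
\begin{align}
M^i \quad \text{and} \quad (1-k_i)M^i, \qquad 1 \leq i \leq r, \label{eq:imb}
\end{align}
and let $D$ be the largest of their absolute values. To each of them, say $d$, we attach the monomial $m = X^d$ if $d \geq 0$ and $m = Y^{-d}$ otherwise. Since $504 = 8 \cdot 63$, the number $c \doteq 504^D/\widehat{m}(8)$ is a positive integer.

Let $G$ be the join of these $2r$ graphs $G_{cm}$; it is connected. Theorem \ref{th:balance} applies with $x = 8$ and $\theta = 504^D$. Hence $n \geq 1$ is in $\mathcal{N}(G)$ if and only if there are integers $s_i,t_i \geq 0$ with
\begin{align}
\sum_i (s_i + t_i) = n, \qquad \sum_i \big(s_i - (k_i-1)t_i\big) M^i = 0. \label{eq:zerosum}
\end{align}

If $n = \sum_i k_it_i \in \mathcal{T}$, then \eqref{eq:zerosum} holds with $s_i = (k_i-1)t_i$.

Conversely, assume \eqref{eq:zerosum}. All numbers in \eqref{eq:imb} are congruent to $1$ modulo $g$, so $g$ divides $n$. If $n > L$, this gives $n \in \mathcal{T}$. If $n \leq L$, each coefficient $s_i - (k_i-1)t_i$ has absolute value less than $M$. The first nonzero coefficient would be divisible by $M$, so they all vanish. Thus $n = \sum_i k_it_i \in \mathcal{T}$. \hfill$\square$

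\section{Proof of Theorem \ref{th:transitive}}\label{sec:transitive}

\subsection{Preliminary results}

The graphs $S$ and $\Sb$ are vertex-transitive by Lemma \ref{lemma:sym}. Both products preserve this property, so $T \doteq T_{s,k}$ is vertex-transitive. Lemmas \ref{lemma:rules} and \ref{lemma:base} give, for all $i,j,n$,
\begin{align}
& \alpha\big(S^{\wedge i} \wedge \Sb^{\wedge j}\big) \leq \min(7^i9^j, 9^i7^j), \label{eq:ij}\\
& \alpha(T^{\wedge n}) \leq (7^s 9^k 7^k)^n = (7^s 63^k)^n.
\end{align}
By Proposition \ref{prop:lex} and Lemma \ref{lemma:monomial}, $\Sb^{\wedge k} \circ S^{\wedge k}$ has capacity at least $63^k$. Since $\mathcal{J}^s$ is independent in $S^{\wedge s}$, it follows that $\Theta(T) = 7^s63^k$.

\subsection{Main proof of Theorem \ref{th:transitive}}

We write a vertex of $T^{\wedge n}$ as $(u,a^n,b^n)$. Here $u \in \mathcal{U}^{ns}$ gathers the coordinates in the factors $S^{\wedge s}$, and $(a_t,b_t) \in \mathcal{U}^k \times \mathcal{U}^k$ is the $t$-th symbol in $\Sb^{\wedge k} \circ S^{\wedge k}$.

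\textbf{(Achievability)} Assume $ns \geq k$. Take all the words such that
\begin{align}
u \in \lbrace a_1 \rbrace \times \mathcal{J}^{ns-k}, \quad b_t = a_{t+1} \text{ for } t < n, \quad b_n \in \mathcal{J}^k.
\end{align}
As $a^n$ is arbitrary, there are $63^{kn}7^{ns} = \Theta(T)^n$ such words. Let two of them be confusable; we mark the second one with primes.

For every $t$, the symbols $a_t,a'_t$ are confusable in $\Sb^{\wedge k}$. They are therefore equal as soon as they are also confusable in $S^{\wedge k}$. This is the case for $t = 1$, because $u,u'$ are confusable. If $a_t = a'_t$, then $b_t,b'_t$ are confusable in $S^{\wedge k}$, which for $t < n$ gives $a_{t+1} = a'_{t+1}$. By induction $a_t = a'_t$ for all $t$. The remaining coordinates lie in $\mathcal{J}$ and are confusable in $S$, so the two words are equal. Hence $n \in \mathcal{N}(T)$.

\textbf{(Converse)} Let $\mathcal{C}$ be independent in $T^{\wedge n}$, with $|\mathcal{C}| = 7^{ns}63^{kn}$. For $a^n \in \mathcal{U}^{kn}$, let $\nu(a^n)$ be the number of codewords whose middle part is $a^n$. We first show that $\nu$ is constant.

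Call \emph{box} a set $B = \gamma_1\mathcal{J} \times ... \times \gamma_{kn}\mathcal{J}$ with $\gamma_i \in \Gamma$, and let $\nu(B)$ be the sum of $\nu$ over $B$. A box is a clique of $\Sb^{\wedge kn}$. The codewords with $a^n \in B$ must then have pairwise distinguishable parts $(u,b^n)$ in $S^{\wedge (ns+kn)}$. By \eqref{eq:ij},
\begin{align}
\nu(B) \leq 7^{ns+kn}. \label{eq:box}
\end{align}
If the $\gamma_i$ are drawn independently and uniformly, each $a^n$ lies in $B$ with probability $9^{-kn}$. The mean of $\nu(B)$ is thus $|\mathcal{C}|\,9^{-kn} = 7^{ns+kn}$, and equality holds in \eqref{eq:box} for every box.

So $\nu$ has the same sums over boxes as the constant function $7^{ns}$. By Lemma \ref{lemma:sym} and tensorization, the indicators of boxes span all real functions on $\mathcal{U}^{kn}$. Hence $\nu = 7^{ns} \geq 1$ everywhere.

For each $a \in \mathcal{U}^k$ we can therefore pick a codeword with middle part $(a, ..., a)$. Let $u(a)$ be its first part. For $a \neq a'$, the two middle parts differ at every $t$, so the symbols $b_t$ cannot distinguish these two codewords. The $63^k$ pairs $(u(a),a)$ thus form an independent set of $S^{\wedge ns} \wedge \Sb^{\wedge k}$. By \eqref{eq:ij} we get $63^k \leq 9^{ns}7^k$, that is, $ns \geq k$. \hfill$\square$

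\section{Proof of Theorem \ref{th:alg}}\label{sec:alg}

\subsection{Preliminary results}

We want a profile whose minimum is $\xi + N$, and the difficulty is that coefficients must be nonnegative. Lemma \ref{lemma:generator} gives a point $z$ at which negative coefficients can be traded for a change in the constant term. It is proved in Appendix \ref{app:generator}.

\begin{lemma}\label{lemma:generator}
Let $\xi$ be a real algebraic number. There are $z \in (7,9)$ and $g,e \in \mathbb{Z}[X]$ with $g(z) = \xi$ and $e(z) = 0$, such that:
\begin{enumerate}
\item $e = e_+ - c$, where $c$ is a positive integer, and $e_+ \in \mathbb{N}[X]$ has no constant term and a positive linear coefficient;
\item all coefficients of $(X-10)\,e$ are nonnegative, except possibly the linear one.
\end{enumerate}
\end{lemma}

\subsection{Main proof of Theorem \ref{th:alg}}

Let $L \geq \max(1,\deg g)$ be an integer, and $A \doteq \sum_{j=1}^L (e_+^j - c^j)$. Then $A(z) = 0$. The non-constant coefficients of $A$ are nonnegative, and those of $X, ..., X^L$ are positive. Fix an integer $K \geq 0$ such that the non-constant coefficients of $g + KA$ are nonnegative. For integers $K', N \geq 0$, let
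\begin{align}
f_1(x) & \doteq g(x) + KA(x) + N, \\
f_2(x) & \doteq f_1(x) + K' \, \frac{63}{x} \, (x-10)\,e(x).
\end{align}
We have $f_1(z) = f_2(z) = \xi + N$.

The derivative of $(x-10)e(x)/x$ at $z$ is $(z-10)e'(z)/z$, which is negative by item 1. Fix $K'$ such that $f_2'(z) \leq 0$; this does not depend on $N$. By item 2, for every large enough $N$ we can write $f_1 = \widehat{p}_1$ and $f_2 = \widehat{p}_2$, with $p_1,p_2 \in \mathbb{N}[X,Y]$ nonzero.

The function $f_1$ is nondecreasing, so $f_1 \geq \xi + N$ on $[z,9]$. The function $f_2$ is convex with $f_2'(z) \leq 0$, so $f_2 \geq \xi + N$ on $[7,z]$. The minimum of $\max(f_1,f_2)$ is therefore $\xi + N$, and Theorem \ref{th:main} gives $\Theta(G_{p_1} \join G_{p_2}) = \xi + N$. \hfill$\square$

\section{Conclusion}

Expanding unions into products, type by type, determines the capacity of all composite graphs (Theorem \ref{th:main}). This settles Q1 and Q2. Apart from closure under addition, there is no restriction on the block lengths at which a zero-error capacity is attained (Theorem \ref{th:semigroup}). Modulo the integers, there is no restriction on the real algebraic values of $\Theta$ (Theorem \ref{th:alg}).

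The minimum of a profile is always algebraic. Our method therefore leaves open whether a Shannon capacity can be transcendental.

\appendices

\section{Proof of Proposition \ref{prop:lex}}\label{app:lex}

A pair that is distinguishable in $G_1 \circ G_2$ is distinguishable in $G_1 \wedge G_2$. This gives $\Theta(G_1 \circ G_2) \leq \Theta(G_1 \wedge G_2)$, as in \cite{sason}. For the other inequality we chain blocks, in the manner of block-Markov coding \cite{cover}.

Let $\mathcal{C}$ be a maximum independent set of $(G_1 \wedge G_2)^{\wedge m}$. Write its elements as $c = (a(c),b(c)) \in \mathcal{V}_1^m \times \mathcal{V}_2^m$, and fix $c_0, c_{n+1} \in \mathcal{C}$. Encode $(c_1, ..., c_n) \in \mathcal{C}^n$ with $n+1$ blocks, the $t$-th block being $(a(c_{t-1}), b(c_t))$.

Suppose that two messages first differ at index $t$. If $a(c_t),a(c'_t)$ are distinguishable, then block $t+1$ separates them. Otherwise $b(c_t),b(c'_t)$ are distinguishable. As $a(c_{t-1}) = a(c'_{t-1})$, block $t$ then separates them. Hence $\Theta(G_1 \circ G_2)^{m(n+1)} \geq |\mathcal{C}|^n$. Let $n \rightarrow \infty$, then take the supremum over $m$. \hfill$\square$

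\section{Proof dependencies}

Theorems \ref{th:main} and \ref{th:balance} rest on Lemmas \ref{lemma:types} and \ref{lemma:weights}. Lemma \ref{lemma:types} uses Lemmas \ref{lemma:normal} and \ref{lemma:monomial}, and Lemma \ref{lemma:weights} uses Lemmas \ref{lemma:rules}--\ref{lemma:base}. Theorem \ref{th:semigroup} uses Theorems \ref{th:main} and \ref{th:balance}. Theorem \ref{th:transitive} uses Proposition \ref{prop:lex} and Lemmas \ref{lemma:monomial}--\ref{lemma:base}. Theorem \ref{th:alg} uses Theorem \ref{th:main} and Lemma \ref{lemma:generator}.

\section{Proofs of Lemma \ref{lemma:normal} and Lemma \ref{lemma:monomial}}\label{app:normal}

We prove Lemma \ref{lemma:normal} by induction. For $N_1$, $S$, $\Sb$, take the single polynomial $1$, $X$, $Y$ respectively. Now let $(p_b)$ and $(q_{b'})$ be families for $G_1$ and $G_2$. For $G_1 \join G_2$, take their union. For $G_1 \sqcup G_2$, take all sums $p_b + q_{b'}$, since $G_{p+q} = G_p \sqcup G_q$. For $G_1 \wedge G_2$, take all products $p_bq_{b'}$, since $G_{pq}$ is isomorphic to $G_p \wedge G_q$ by distributivity. All profiles are positive, so the identity $f = \max \widehat{p}$ is preserved in each case.

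For Lemma \ref{lemma:monomial}, let $m = X^iY^j$. If $i \geq j$, use the diagonal in $j$ copies of $S \wedge \Sb$, and $\mathcal{J}$ in the other $i-j$ copies of $S$. This independent set has size $63^j7^{i-j} = \widehat{m}(7)$. If $i \leq j$, the same construction with the Fano lines in place of $\mathcal{J}$ gives $63^i7^{j-i} = \widehat{m}(9)$. \hfill$\square$

\section{Proof of Lemma \ref{lemma:rules}}\label{app:rules}

All four claims pass to limits. We can thus assume that $Q$ is rational, and that $w_1,w_2$ come from representations $(E^1_a)$, $(E^2_b)$. Tensoring with an identity matrix does not change a weight, so we can also assume that both have the same size $D$.

1) Suppose that $\sum_{v \in \mathcal{C}} y_v = 0$, with $y_v$ in the image of $E^1_v$. Applying $E^1_v$ gives $y_v = 0$. The sum of these images is therefore direct, and $\sum_{v \in \mathcal{C}} \rank(E^1_v) \leq D$.

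2) Take the matrices $E^1_a \otimes E^2_b$.

3) Let $\Pi_1,\Pi_2$ be diagonal $0/1$ matrices of a common size $D'$, with disjoint supports and $\rank(\Pi_i) = Q(i)D'$. Take $E^i_v \otimes \Pi_i$ on $G_i$.

4) Take $E^i_v$ on $G_i$. There is no condition between the two parts. \hfill$\square$

\section{Proof of Lemma \ref{lemma:sym}}\label{app:sym}

Let $W$ be the even-weight subspace of $\mathbb{F}_2^7$, and $\sigma$ the standard bilinear form restricted to $W$. This form is alternating. It is nondegenerate, because $W^\perp$ is spanned by the all-ones vector, which is not in $W$.

Complementation $u \mapsto u^c$ identifies $\mathcal{U}$ with $W \setminus \lbrace 0 \rbrace$, and $|u \cap v| \equiv 1 + \sigma(u^c,v^c) \pmod 2$. Under this identification, two vertices $y,y'$ are distinguishable in $S$ exactly when $\sigma(y,y') = 1$. Each vertex $y$ has $32$ such partners. Every such ordered pair extends to a symplectic basis of $W$. Hence $\Gamma$ is transitive on the $63$ vertices, and on the $63 \cdot 32$ ordered distinguishable pairs.

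Let $\phi \in \mathbb{R}^{\mathcal{U}}$ sum to zero on every set $\gamma\mathcal{J}$; we must show that $\phi = 0$. For a uniform $\gamma \in \Gamma$, the set $\gamma\mathcal{J}$ contains a given vertex with probability $1/9$. It contains a given distinguishable pair with probability $42/(63 \cdot 32) = 1/48$. Averaging the square of the sum of $\phi$ over $\gamma\mathcal{J}$ gives
\begin{align}
0 = \frac{1}{9}\|\phi\|_2^2 + \frac{1}{48} \sum_{(y,y') \,:\, \sigma(y,y') = 1} \phi(y)\phi(y'). \label{eq:second}
\end{align}
Extend $\phi$ to $W$ by $\phi(0) = 0$. The symmetric matrix $F = \big((-1)^{\sigma(y,y')}\big)_{y,y' \in W}$ satisfies $F^2 = 64I$, so its operator norm is $8$. The last sum in \eqref{eq:second} equals
\begin{align}
\frac{1}{2}\Big( \big(\textstyle\sum_y \phi(y)\big)^2 - \phi^{\mathsf T} F \phi \Big) \geq -4\|\phi\|_2^2.
\end{align}
Thus $0 \geq (\frac{1}{9} - \frac{1}{12})\|\phi\|_2^2$, and $\phi = 0$. \hfill$\square$

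\section{Proof of Lemma \ref{lemma:base}}\label{app:base}

\textbf{(Weight $1/9$, any field)} Each of $S$ and $\Sb$ has a clique $\mathcal{K}$ of size $7$, namely an independent set of the other. Let $E_u$ be the diagonal matrix indexed by $\Gamma$ whose entry at $\gamma$ is $1$ if $u \in \gamma\mathcal{K}$, and $0$ otherwise. Distinguishable vertices lie in no common clique, so this is a representation. By transitivity, its weight is $7/63 = 1/9$.

\textbf{(Weight $1/7$ for $S$ over $\mathbb{F}_2$)} Let $\mathbf{1}_u \in \mathbb{F}_2^7$ be the indicator vector of $u$, and $E_u \doteq \mathbf{1}_u\mathbf{1}_u^{\mathsf T}$. Then $E_uE_v = |u \cap v| \, \mathbf{1}_u\mathbf{1}_v^{\mathsf T}$. This equals $E_u$ if $u = v$, and vanishes if $|u \cap v|$ is even.

\textbf{(Weight $1/7$ for $\Sb$ over $\mathbb{Q}$)} Let $(\mathbf{e}_i)$ be the standard basis of $\mathbb{Q}^8$. For $u \in \mathcal{U}$, define $r_u$ as follows:
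\begin{itemize}
\item if $u = \lbrace i \rbrace$, then $r_u = \mathbf{e}_i - \mathbf{e}_8$;
\item if $|u| = 3$, then $r_u$ is $+1$ on $u \cup \lbrace 8 \rbrace$ and $-1$ elsewhere;
\item if $\lbrace 1, ..., 7 \rbrace \setminus u = \lbrace i, j \rbrace$ with $i<j$, then $r_u = \mathbf{e}_i - \mathbf{e}_j$.
\end{itemize}
Up to scaling these are roots of $E_7$. They lie in the $7$-dimensional space of vectors with zero sum. Let $u \neq v$ have an odd intersection. We check that $r_u \perp r_v$, according to the sizes $(|u|,|v|)$; the case $(1,1)$ cannot occur.
\begin{itemize}
\item For $(1,5)$ and $(5,5)$, the supports are disjoint.
\item For $(1,3)$ and $(5,3)$, the vector $r_v$ takes the same value at the two points of the support of $r_u$.
\item For $(3,3)$, we have $|u \cap v| = 1$, so the two vectors agree in exactly four of the eight coordinates.
\end{itemize}
The orthogonal projections of that $7$-dimensional space onto the lines $\mathbb{Q}r_u$ form the required representation. \hfill$\square$

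\section{Proof of Lemma \ref{lemma:generator}}\label{app:generator}

\textbf{(Choice of $z$)} Let $\xi = \xi_1, ..., \xi_d$ be the conjugates of $\xi$. Fix an integer $q \geq 2$ such that $q\xi$ is an algebraic integer, and let $R \doteq \mathbb{Z}[1/q]$. As $R$ is dense in $\mathbb{R}$, we can pick $r \in R \setminus \lbrace \xi \rbrace$ so close to $\xi$ that the numbers $\eta_i \doteq 1/(\xi_i - r)$ satisfy $|\eta_i| \leq |\eta_1|/2$ for all $i \geq 2$.

Choose $\epsilon = \pm q^s$, with $s$ large enough for two conditions. First, $\epsilon\eta_1 \geq 76d + 18$. Second, $\ell\epsilon\eta_1$ is an algebraic integer for some integer $\ell$ coprime to $q$. Then choose an integer $a \equiv 1 \pmod q$ such that
\begin{align}
z \doteq a/q + \epsilon\eta_1 \in (7,9).
\end{align}
The conjugates of $z = z_1$ are the numbers $z_i = a/q + \epsilon\eta_i$, and
\begin{align}
\re z_i \leq z - \epsilon\eta_1/2 \leq -38d \quad \text{for } i \geq 2. \label{eq:conj}
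\end{align}

\textbf{(Existence of $g$)} The numbers $q\ell z_i = \ell a + q(\ell\epsilon\eta_i)$ are the roots of a monic integer polynomial. Its constant term $a_0$ is congruent to $(-\ell a)^d$ modulo $q$, so it is coprime to $q$. Evaluating this polynomial at $q\ell z$ shows that $a_0 \in q\mathbb{Z}[z]$. By B\'ezout's identity, $1 \in q\mathbb{Z}[z]$. Thus $R \subseteq \mathbb{Z}[z]$, and $\eta_1 = (z - a/q)/\epsilon \in \mathbb{Z}[z]$.

The number $\xi - r = 1/\eta_1$ satisfies a monic equation of degree $d$ over $R$. Multiplying this equation by $\eta_1^{d-1}$ gives $\xi - r \in R[\eta_1]$. Hence $\xi \in \mathbb{Z}[z]$, which provides $g$.

\textbf{(Existence of $e$)} Say that a real polynomial $P = \sum_j P_jX^j$ has \emph{decay} $\rho$ if $0 \leq P_{j+1} \leq \rho P_j$ for all $j \geq 0$. If $P$ and $P^*$ have positive decays $\rho$ and $\rho^*$, their product has decay $\rho + \rho^*$, because
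\begin{align}
(PP^*)_{j+1} & = P_0P^*_{j+1} + \textstyle\sum_{i=0}^{j} P_{i+1}P^*_{j-i} \nonumber\\
& \leq (\rho^* + \rho)(PP^*)_j.
\end{align}

Let $h \doteq \prod_{i \geq 2}(1 - X/z_i)$. It is a product of at most $d$ real factors, each of the form
\begin{align}
1 + \frac{X}{|z_i|} \quad \text{or} \quad 1 + \frac{2|\re z_i|}{|z_i|^2}X + \frac{X^2}{|z_i|^2}.
\end{align}
By \eqref{eq:conj} each factor has decay $1/(19d)$. So $h$ has decay $1/19$, and $h_0 = 1$.

The polynomial $(X-z)h$ is proportional to $\prod_i (X - z_i) \in \mathbb{Q}[X]$. Let $e$ be a positive multiple of $(X-z)h$ with integer coefficients.

The constant term of $(X-z)h$ is $-z < 0$. For $j \geq 1$, its coefficient of $X^j$ is $h_{j-1} - zh_j \geq \frac{10}{19}h_{j-1} \geq 0$, and it is positive for $j = 1$. This proves item 1.

The constant term of $(X-10)(X-z)h$ is $10z > 0$. For $j \geq 2$, its coefficient of $X^j$ is
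\begin{align}
h_{j-2} - (10+z)h_{j-1} + 10zh_j \geq h_{j-2} - 19h_{j-1} \geq 0.
\end{align}
This proves item 2. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{shannon} C. E. Shannon, ``The zero error capacity of a noisy channel,'' \emph{IRE Trans. Inf. Theory}, vol.~2, no.~3, pp.~8--19, 1956.

\bibitem{alonlubetzky} N. Alon and E. Lubetzky, ``The Shannon capacity of a graph and the independence numbers of its powers,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, no.~5, pp.~2172--2176, 2006.

\bibitem{lovasz} L. Lov\'asz, ``On the Shannon capacity of a graph,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, no.~1, pp.~1--7, 1979.

\bibitem{lavisason} N. Lavi and I. Sason, ``Advances in the Shannon capacity of graphs,'' arXiv:2509.24600, 2025.

\bibitem{charpenay} N. Charpenay, M. Le Treust, and A. Roumy, ``Complementary graph entropy, AND product, and disjoint union of graphs,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2023.

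\bibitem{guo} F. Guo and Y. Watanabe, ``On graphs in which the Shannon capacity is unachievable by finite product,'' \emph{IEEE Trans. Inf. Theory}, vol.~36, no.~3, pp.~622--623, 1990.

\bibitem{schrijver} A. Schrijver, ``On the Shannon capacity of sums and products of graphs,'' \emph{Indag. Math.}, vol.~34, no.~1, pp.~37--41, 2023.

\bibitem{sason} I. Sason, ``Shannon capacity and related graph invariants for lexicographic products,'' arXiv:2608.06573, 2026.

\bibitem{haemers} W. Haemers, ``On some problems of Lov\'asz concerning the Shannon capacity of a graph,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, no.~2, pp.~231--232, 1979.

\bibitem{alon} N. Alon, ``The Shannon capacity of a union,'' \emph{Combinatorica}, vol.~18, no.~3, pp.~301--310, 1998.

\bibitem{blasiak} A. Blasiak, ``A graph-theoretic approach to network coding,'' Ph.D. dissertation, Cornell University, 2013.

\bibitem{bukhcox} B. Bukh and C. Cox, ``On a fractional version of Haemers' bound,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~6, pp.~3340--3348, 2019.

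\bibitem{hu} S. Hu, I. Tamo, and O. Shayevitz, ``A bound on the Shannon capacity via a linear programming variation,'' \emph{SIAM J. Discrete Math.}, vol.~32, no.~3, pp.~2229--2241, 2018.

\bibitem{vrana} P. Vrana, ``Probabilistic refinement of the asymptotic spectrum of graphs,'' \emph{Combinatorica}, vol.~41, pp.~873--904, 2021.

\bibitem{zuiddam} J. Zuiddam, ``The asymptotic spectrum of graphs and the Shannon capacity,'' \emph{Combinatorica}, vol.~39, pp.~1173--1184, 2019.

\bibitem{peeters} R. Peeters, ``Orthogonal representations over finite fields and the chromatic number of graphs,'' \emph{Combinatorica}, vol.~16, no.~3, pp.~417--431, 1996.

\bibitem{leung} D. Leung, L. Man\v{c}inska, W. Matthews, M. Ozols, and A. Roy, ``Entanglement can increase asymptotic rates of zero-error classical communication over classical channels,'' \emph{Commun. Math. Phys.}, vol.~311, pp.~97--111, 2012.

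\bibitem{cover} T. M. Cover and A. El Gamal, ``Capacity theorems for the relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, no.~5, pp.~572--584, 1979.

\end{thebibliography}

\end{document}
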